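\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bV}{\mathbb V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
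\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\title{Nonlinear memory effects in the homogenization of a viscous fluid carrying elastic particles at finite concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an incompressible Navier--Stokes fluid which carries hyperelastic particles of size $\ep$. The particles start from rest on a lattice of period $\ep$ in the three-dimensional torus, and they fill a fixed fraction of the volume. Nothing is linearized: the particles travel, rotate and undergo finite strains, and the interfaces are free boundaries.

We prove that the limit as $\ep\to0$ is a nonlinear, frame-indifferent fluid with memory. Its stress at a material point is determined by the history of the deformation gradient at that point, through a free boundary problem in one cell. On every time interval where the limit solution is regular, the microscopic problem has a unique smooth solution for $\ep$ small, the particles do not collide, and the error is of order $\ep$ in the uniform norm. The solution also has a two-scale expansion to every order. No smallness is assumed on the concentration, the force or the time interval. The result covers flows in which each particle overtakes any prescribed number of its neighbors.
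\end{abstract}

\section{Introduction}

The purpose of this paper is to derive the equations of a nonlinear fluid with memory from a mixture whose constituents have no memory: a Newtonian liquid and purely elastic particles. A flowing suspension remembers its past for two reasons. The particles store elastic energy, and the flow rearranges them. The second mechanism is lost when the equations are linearized around a fixed geometry.

\medskip

Homogenization theory explains the first mechanism for small vibrations. Sanchez-Palencia \cite{San} obtained convolution laws for linearized mixtures of an elastic solid and a viscous fluid; see also \cite{Fle,GiMi}. Our starting point is the recent paper of Casado-D\'{\i}az and Hormigo-Molina \cite{CaHo}. They consider heavy elastic particles with vanishing volume fraction in a Stokes fluid, and they obtain a Stokes system with a convolution term. In all these works the interfaces are frozen. For a suspension this is a severe restriction, because the particles should move much less than their own size.

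\medskip

For particles which do move, the rigorous results known to us concern dilute suspensions; see for instance \cite{HoSc,Due,HMS,BFRZ}. At a fixed volume fraction, Duerinckx and Gloria \cite{DuGl} derived the effective viscosity of a given configuration of rigid particles, without its evolution. H\"ofer, Leocata and Mecherbet \cite{HLM} derived a viscoelastic stress for dilute Brownian particles with frozen centers.

\medskip

The nonlinear problem has long been studied by formal methods. Goddard and Miller \cite{GoMi} and Roscoe \cite{Ros} computed the rheology of a dilute suspension of deformable spheres. The closest antecedent of our limit model is due to L\'evy and Sanchez-Palencia \cite{LeSa}. For a concentrated periodic suspension of rigid particles, their two-scale expansion gives a fluid whose microstructure evolves with the flow. Rigorous results at finite strain are available for solids. We mention \cite{NeSc} for elastostatics with small loads and \cite{Gah} for perforated viscoelastic materials with a second-gradient energy. For large loads, M\"uller \cite{Mul} showed that buckling can invalidate the one-cell formula of elastostatics.

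\medskip

Here we homogenize the full free boundary problem which couples the Navier--Stokes equations with nonlinear elastodynamics. The particles have no internal viscosity and no regularizing term is added. We take material constants of order one and a fixed volume fraction. (In the scaling of \cite{CaHo}, a load of order one produces strains of the order of the inverse of the particle size, so that scaling is tied to the linear theory.) The limit deformation $\eta$ solves
$$\langle\rho\rangle\big(\partial^2_{tt}\eta-f(t,\eta)\big)=\dv_x\cP[\nabla_x\eta],$$
where $\langle\rho\rangle$ is the mean density and $\cP[G](t)$ depends on the values of $G$ up to time $t$. We prove the following.
\begin{itemize}
\item For every smooth force, switched on at $t=0$, the limit problem has a unique regular solution on a maximal interval $[0,T^*)$ (Theorem \ref{thlim}).
\item For every $T<T^*$ and $\ep$ small, the microscopic problem has a unique smooth solution on $[0,T]$. It converges with rate $\ep$ and has a complete two-scale expansion (Theorem \ref{thhom}, the main result).
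\item The limit is a simple material in the sense of Noll \cite{Nol}, and it is dissipative (Theorem \ref{thlaw}).
\item Regular solutions include shear flows of arbitrarily large strain (Proposition \ref{prlarge}).
\end{itemize}
To our knowledge, this is the first homogenization theorem for a three-dimensional suspension of freely moving particles at a fixed volume fraction. It requires a periodic initial arrangement, although the cell may contain any number of particles of any smooth shape. The random case remains open.

\medskip

For fixed $\ep$, local existence for a system of this type was proved by Coutand and Shkoller \cite{CoSh}. The difficulty is to reach a time independent of $\ep$, and this requires pointwise bounds on a rapidly oscillating strain. We treat $y=x/\ep$ as an independent variable in the nonlinear problem itself. This device is the singular system of Joly, M\'etivier and Rauch \cite{JMR} in geometric optics. Derivatives in $x$ then become tangent to the interfaces. After separating the mean in $y$, we obtain a family of equations which depends smoothly on $\ep$ and which is the homogenized problem at $\ep=0$. We invert its linearization uniformly in $\ep$, with a fixed loss of derivatives, and apply the Nash--Moser theorem \cite{Ham}. We only need each particle to be stable when its boundary is clamped. Every other mode of deformation has to move the fluid, and viscosity bounds its growth rate independently of $\ep$.

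\subsection*{Organization of the paper}

Section 2 fixes the notation. Section 3 describes the microscopic problem, the limit problem and the family of equations which connects them. Section 4 contains the uniform estimates for the linearized equations. The main theorems are stated and proved in Section 5.

\section{Notation}
\begin{itemize}
\item $\T=\R^3/\Z^3$ and $Y=(-1/2,1/2)^3$. Functions on $\T$ are identified with periodic functions, and $\langle h\rangle=\int_Yh\,dy$.
\item For a matrix $M$, $\sym M=(M+M^T)/2$ and $\cof M=(\det M)M^{-T}$. We write $(\nabla\phi)_{ij}=\partial_j\phi_i$ and $e(\phi)=\sym\nabla\phi$. The divergence of a matrix is taken by rows. A dot denotes a time derivative.
\item Functions of time are defined for $t\le T$. They are \emph{causal} if they vanish for $t\le0$.
\item A function is \emph{piecewise smooth} if its restriction to each phase, solid or liquid, is $C^\infty$ up to the boundary in all its variables. Pointwise conditions on such a function are understood on the closure of each phase. We denote by $|h|_n$ the sum of the $C^n$ norms of the restrictions.
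\item At a fixed time, $\|\cdot\|$ is the norm of $L^2(\T\times\T)$ and $\iint$ is the integral over $\T\times\T$. A subscript $s$ or $l$ restricts $y$ to the solid or to the liquid.
\item $c$, $C$ and $C_n$ are positive constants independent of $\ep$.
\item We often use the interpolation inequality
\begin{equation}\label{interp}
|a|_{i+j}\,|b|_{i+n-j}\le C_{i,n}\big(|a|_i\,|b|_{i+n}+|a|_{i+n}\,|b|_i\big),\qquad 0\le j\le n,
\end{equation}
which also holds with Sobolev norms for $b$.
\end{itemize}

\section{Problem setting}

Let $\cO$ be a nonempty open set with $C^\infty$ boundary, not necessarily connected, such that
$$\overline{\cO}\subset Y,\qquad Y^l:=Y\setminus\overline{\cO}\ \hbox{ is connected.}$$
For $1/\ep\in\mathbb N$, the particles and the liquid initially occupy the subsets of $\T$
$$\Omega^s_\ep=\bigcup_{k\in\Z^3}\ep(k+\cO),\qquad \Omega_\ep^l=\T\setminus\overline{\Omega^s_\ep}.$$
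The density $\rho(y)$ equals $\rho^s>0$ in $\cO$ and $\rho^l>0$ in $Y^l$. The viscosity is $\mu>0$. The stored energy $W$ is $C^\infty$ on the matrices with positive determinant, and
\begin{equation}\label{hypW}
W(RF)=W(F)\ \ \forall R\in SO(3),\qquad W'(I)=0,\qquad W''(I)M:M\ge c\,|\sym M|^2.
\end{equation}
The first Piola--Kirchhoff stress is
\begin{equation}\label{stress}
\Sigma(y,F,\dot F,p)=\begin{cases}W'(F)&\hbox{if }y\in\cO,\\ \big(2\mu\sym(\dot FF^{-1})-pI\big)\cof F&\hbox{if }y\in Y^l.\end{cases}
\end{equation}
Both $\rho$ and $\Sigma$ are extended periodically in $y$. The force per unit mass $f(t,x)$ is smooth and causal.

Let $\eta_\ep(t,x)$ be the position at time $t$ of the material point $x$. The microscopic problem is
\begin{equation}\label{Peps}
\begin{cases}
\rho(x/\ep)\big(\ddot\eta_\ep-f(t,\eta_\ep)\big)=\dv\Sigma(x/\ep,\nabla\eta_\ep,\nabla\dot\eta_\ep,p_\ep)&\hbox{in }(0,T)\times\T,\\
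\det\nabla\eta_\ep=1&\hbox{in }(0,T)\times\Omega^l_\ep,\\
\eta_\ep=x,\quad p_\ep=0&\hbox{for }t\le0.
\end{cases}
\end{equation}
A \emph{smooth solution} is a piecewise smooth pair such that $\eta_\ep-x$ is continuous and periodic, $\det\nabla\eta_\ep>0$, and the first equation holds in the sense of distributions. Thus (\ref{Peps}) consists of the Navier--Stokes equations in the moving domain $\eta_\ep(t,\Omega_\ep^l)$, nonlinear elastodynamics in the particles, and continuity of velocity and traction on the interfaces. The following lemma shows that a smooth solution has no collisions.

\begin{lemma}\label{leinj}
Let $\Psi:\R^3\to\R^3$ be continuous and piecewise smooth, with $\det\nabla\Psi>0$ and $|\nabla\Psi|,|(\nabla\Psi)^{-1}|\le L$. Then $\Psi$ is a bijection, and $\Psi$ and $\Psi^{-1}$ are $L$-Lipschitz.
\end{lemma}
\begin{proof}
At a point of an interface, the two limits of $\nabla\Psi$ differ by a matrix of rank at most one. The determinant is therefore affine, and hence positive, on the segment which joins them. By Clarke's inverse function theorem \cite{Cla}, $\Psi$ has a Lipschitz inverse near every point. The gradient of this inverse is bounded by $L$. Hence rectifiable paths can be lifted, and $\Psi$ is a covering of $\R^3$, that is, a homeomorphism.
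\end{proof}

We now describe the limit problem. A \emph{history} is a smooth matrix function $G(t)$ equal to $I$ for $t\le0$. Its cell problem consists in finding causal, periodic, piecewise smooth functions $\chi(t,y)$ and $p(t,y)$, with $\chi$ continuous and $\langle\chi\rangle=0$, such that
\begin{equation}\label{cell}
F=G+\nabla_y\chi,\qquad \dv_y\Sigma(y,F,\dot F,p)=0\ \hbox{ in }\T,\qquad \det F=1\ \hbox{ in }Y^l.
\end{equation}
This is the inertialess motion of a periodic suspension whose lattice is $G(t)\Z^3$. A solution is called \emph{regular} if, for some $c>0$ and every $t\le T$,
\begin{equation}\label{reg}
\det F>0,\qquad \int_{\cO}W''(F)\nabla\phi:\nabla\phi\,dy\ge c\int_{\cO}|\nabla\phi|^2dy\quad\forall\,\phi\in H^1_0(\cO)^3.
\end{equation}
These conditions are stable under small uniform perturbations of $F$, and they hold for $F=I$ by (\ref{hypW}). The second one says that a particle with clamped boundary does not buckle. Regular solutions are unique (Lemma \ref{leuni} below). When one exists we say that $G$ is \emph{admissible} and we set
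\begin{equation}\label{law}
\cP[G](t)=\big\langle\Sigma(y,F,\dot F,p)\big\rangle(t).
\end{equation}
The homogenized problem is
\begin{equation}\label{Phom}
\langle\rho\rangle\big(\ddot\eta-f(t,\eta)\big)=\dv_x\cP[\nabla\eta(\cdot,x)]\ \hbox{ in }(0,T)\times\T,\qquad \eta=x\ \hbox{ for }t\le0.
\end{equation}
A \emph{regular solution} of (\ref{Phom}) is a smooth solution, with $\eta-x$ periodic, whose cell solutions $\chi(t,x,y)$, $p(t,x,y)$ are piecewise smooth in all the variables and satisfy (\ref{reg}) uniformly in $x$.

\medskip

Let us write (\ref{Peps}) and (\ref{Phom}) as a single equation. We denote by $\cX$ the Fr\'echet space of causal, periodic, piecewise smooth triples $U=(u_0,u_1,p)$, where $u_0=u_0(t,x)$, the function $u_1=u_1(t,x,y)$ is continuous with $\langle u_1\rangle=0$, and $p=p(t,x,y)$ is defined for $y$ in the liquid. For $u=(u_0,u_1)$ and any $\ep\in[-1,1]$ we put
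\begin{equation}\label{iD}
\iota u=u_0+\ep u_1,\qquad Du=\nabla_x\iota u+\nabla_yu_1,\qquad F=I+Du.
\end{equation}
Observe that
\begin{equation}\label{iD2}
(\nabla_y+\ep\nabla_x)\,\iota u=\ep Du.
\end{equation}
With $\Sigma=\Sigma(y,F,\dot F,p)$ and $\mathcal R=\rho\big(\iota\ddot u-f(t,x+\iota u)\big)-\dv_x\Sigma$, we define $\Phi(\ep,f,U)=(\Phi_0,\Phi_1,\Phi_2)$ by
\begin{equation}\label{Phi}
\Phi_0=\langle\mathcal R\rangle,\qquad -\Delta_y\Phi_1=\ep\big(\mathcal R-\langle\mathcal R\rangle\big)-\dv_y\Sigma,\quad\langle\Phi_1\rangle=0,\qquad \Phi_2=(\det F-1)_{|Y^l}.
\end{equation}
The equation for $\Phi_1$ is a transmission problem for the Laplacian on $\T$, in which $t$ and $x$ are parameters. Its solution is continuous and piecewise smooth, with a fixed loss of derivatives. Hence $\Phi(\ep,f,U)\in\cX$. For every smooth pair $\phi=(\phi_0(x),\phi_1(x,y))$ with $\langle\phi_1\rangle=0$, we have
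\begin{equation}\label{Phiweak}
\iint\Phi_0\cdot\phi_0+\nabla_y\Phi_1:\nabla_y\phi_1=\iint\rho\big(\iota\ddot u-f(t,x+\iota u)\big)\cdot\iota\phi+\Sigma:D\phi.
\end{equation}

For $\ep=0$, the equation $\Phi=0$ is exactly (\ref{cell}), (\ref{Phom}), with $\eta=x+u_0$ and $\chi=u_1$. For $\ep\ne0$ it says that $\det F=1$ in the liquid and $\mathcal R=\ep^{-1}\dv_y\Sigma$. The last equation holds pointwise in each phase, and the traction is continuous across $\partial\cO$. Therefore, if $1/\ep\in\mathbb N$ and $\det F>0$, the functions
\begin{equation}\label{restr}
\eta_\ep(t,x)=x+\iota u(t,x,x/\ep),\qquad p_\ep(t,x)=p(t,x,x/\ep)
\end{equation}
form a smooth solution of (\ref{Peps}), with $\nabla\eta_\ep=F(t,x,x/\ep)$.

\section{A priori estimates}

In this section we fix $T$, a force $\bar f$ and an element $\bar U\in\cX$ such that $\bar F=I+\nabla_x\bar u_0+\nabla_y\bar u_1$ satisfies (\ref{reg}) uniformly in $x$. For a small $\delta_0\in(0,1)$, let
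$$\cU=\big\{(\ep,f,U):\ |\ep|+|f-\bar f|_5+|U-\bar U|_5<\delta_0\big\}.$$
All the constants will be uniform on $\cU$. We do not assume that $\Phi(\ep,f,U)=0$. The result we need is the following.

\begin{proposition}\label{prtame}
There exist $\delta_0>0$ and $n_0\in\mathbb N$ such that, for every $(\ep,f,U)\in\cU$ and $K\in\cX$, the equation $\partial_U\Phi(\ep,f,U)(w,q)=K$ has a unique solution $(w,q)=(w_0,w_1,q)\in\cX$. For every $n\ge0$,
\begin{equation}\label{tame}
|(w,q)|_n\le C_n\Big(|K|_{n+n_0}+\big(|U|_{n+n_0}+|f|_{n+n_0}\big)|K|_{n_0}\Big).
\end{equation}
\end{proposition}

The linearization of the stress is
$$S(w,q)=\bA Dw\ \hbox{ in the solid},\qquad S(w,q)=\bV D\dot w+\bB Dw-qN\ \hbox{ in the liquid},$$
where
$$\bA=W''(F),\qquad N=\cof F,\qquad \bV M=2\mu\sym(MF^{-1})N,\qquad \bB=\partial_F\Sigma.$$
Let $\cH$ be the completion of the smooth pairs $\phi$ for the norm $(\|\iota\phi\|^2+\|D\phi\|^2)^{1/2}$. For $\ep=0$ it is $H^1(\T)^3\times L^2(\T;H^1(\T)^3/\R^3)$. For $\ep\ne0$, the map $\iota$ identifies it with the space of functions of $L^2(\T\times\T)^3$ whose derivatives $\nabla_x+\ep^{-1}\nabla_y$ are in $L^2$.

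By (\ref{Phiweak}), the equation in Proposition \ref{prtame} is the case $\delta=0$ of
\begin{equation}\label{lin}
\begin{cases}\displaystyle m(\ddot w,\phi)+\iint b\,\iota w\cdot\iota\phi+S(w,q):D\phi=\iint g\cdot\iota\phi+H:D\phi\quad\forall\,\phi\in\cH,\\[2mm]
N:Dw=k\ \hbox{ in the liquid},\end{cases}
\end{equation}
where $b=-\rho\nabla f(t,x+\iota u)$,
$$m(\phi,\phi')=\iint\rho\,\iota\phi\cdot\iota\phi'+\delta\,D\phi:D\phi',\qquad 0\le\delta\le1,$$
and, since $\nabla_y\phi_1=D\phi-\nabla_x\iota\phi$,
\begin{equation}\label{data}
H=\nabla_yK_1,\qquad g=K_0+\dv_xH,\qquad k=K_2.
\end{equation}
The parameter $\delta$ will only serve to construct the solution. We write
$$a_n=1+|(\bA,\bB,\bV,N,b)|_n,\qquad h_n=|(g,H,k)|_n.$$
Then $a_3\le C$ and
\begin{equation}\label{anhn}
a_n\le C_n\big(1+|U|_{n+2}+|f|_{n+2}\big),\qquad h_n\le C_n|K|_{n+2}.
\end{equation}

To use the geometry of the cell, we restrict functions to the leaves $y\mapsto(\xi+\ep y,y)$, $\xi\in\T$. We put $h^\xi(y)=h(\xi+\ep y,y)$ for $y\in\R^3$, so that
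$$\iint h=\int_\T\int_Yh^\xi\,dy\,d\xi.$$
If $\phi\in\cH$, then $(D\phi)^\xi$ is, for a.e.\ $\xi$, the gradient of a function $\phi^{[\xi]}\in H^1_{loc}(\R^3)^3$. Up to a constant,
$$\phi^{[\xi]}=\ep^{-1}(\iota\phi)^\xi\ \hbox{ if }\ep\ne0,\qquad \phi^{[\xi]}=\nabla\phi_0(\xi)y+\phi_1(\xi,y)\ \hbox{ if }\ep=0.$$
Conversely, every $\psi\in L^2(\T;H^1_0(Y))^3$ defines an element $\widehat\psi\in\cH$ such that $(\iota\widehat\psi)^\xi=\ep\psi(\xi)$ and $(D\widehat\psi)^\xi=\nabla\psi(\xi)$ in $Y$. Finally, $F^\xi$ is the gradient of $\Psi^\xi=y+u^{[\xi]}$. For $\delta_0$ small, Lemma \ref{leinj} applies to $\Psi^\xi$, and $F^\xi$ is close to $\bar F(t,\xi,\cdot)$ in the piecewise $C^3$ norm on bounded sets.

\begin{lemma}\label{lecoer}
For $\delta_0$ small, every $t\le T$ and every $\phi\in\cH$, we have
\begin{align}
\iint_s\bA D\phi:D\phi&\ge c\|D\phi\|^2-C\|D\phi\|_l^2,\label{gard}\\
\iint_l\bV D\phi:D\phi&\ge c\|D\phi\|_l^2.\label{korn}
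\end{align}
Moreover, there exist linear operators $\cB(t):L^2(\T\times Y^l)\to\cH$ such that
\begin{equation}\label{bog}
N:D\cB k=k\ \hbox{ in the liquid},\qquad \|\cB k\|_{\cH}+\|\dot\cB k\|_{\cH}\le C\|k\|_l.
\end{equation}
\end{lemma}
\begin{proof}
Since $Y^l$ is connected, there is a bounded extension operator $\cE:H^1(Y^l)\to H^1(Y)$ which preserves constants and satisfies $\|\nabla\cE\phi\|_{L^2(Y)}\le C\|\nabla\phi\|_{L^2(Y^l)}$. The matrix $F^\xi$ satisfies (\ref{reg}) with a uniform constant. We apply this to $\phi^{[\xi]}-\cE\phi^{[\xi]}\in H^1_0(\cO)^3$, use Young's inequality and integrate in $\xi$. This gives (\ref{gard}).

To prove (\ref{korn}), we first show that for $\varphi\in H^1(Y^l)^3$ there is a skew-symmetric matrix $\omega$, linear in $\varphi$, such that
\begin{equation}\label{kornloc}
\|\nabla(\varphi-\omega\Psi^\xi)\|_{L^2(Y^l)}\le C\big\|\sym\big(\nabla\varphi\,(F^\xi)^{-1}\big)\big\|_{L^2(Y^l)}.
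\end{equation}
Take a member $F_0$ of the compact family $\{\bar F(t,x,\cdot)\}$. Korn's inequality in the corresponding deformed domain gives $\|\nabla\varphi\|_{L^2(Y^l)}\le C\|\sym(\nabla\varphi F_0^{-1})\|_{L^2(Y^l)}$ whenever $\int_{Y^l}\nabla\varphi F_0^{-1}dy$ is symmetric. If $F^\xi$ is uniformly close to $F_0$, there is a unique $\omega$ for which $\varphi-\omega\Psi^\xi$ has this symmetry property, and we can replace $F_0$ by $F^\xi$ in the inequality by absorbing the error. A finite covering of the family proves (\ref{kornloc}).

For $\phi\in\cH$, let $\varphi^\xi=\phi^{[\xi]}-\omega(\xi)\Psi^\xi$ be the function in (\ref{kornloc}), and set
$$\psi(\xi)=\cE\varphi^\xi-\varphi^\xi,\qquad L=D(\phi+\widehat\psi)F^{-1}.$$
Then $L=D\phi\,F^{-1}$ in the liquid and $L^\xi=\omega(\xi)+\nabla\cE\varphi^\xi(F^\xi)^{-1}$ in $Y$. Hence $\|\sym L\|\le C\|\sym L\|_l$.

Next, $\iint\det(I+Du')=1$ for every Lipschitz pair $u'$. For $\ep\neq0$ this is the usual null Lagrangian identity for the commuting derivatives $\partial_{x_j}+\ep^{-1}\partial_{y_j}$, and for $\ep=0$ it follows by continuity. Differentiating it twice at $u$ and using density, we get
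$$\iint\big((\tr L)^2-\tr(L^2)\big)\det F=0.$$
As $|L|^2=2|\sym L|^2-\tr(L^2)$, it follows that
$$\iint|L|^2\det F\le2\iint|\sym L|^2\det F\le C\|\sym L\|_l^2.$$
This proves (\ref{korn}), because $\bV M:M=2\mu|\sym(MF^{-1})|^2\det F$.

For (\ref{bog}), we extend $k\in L^2(Y^l)$ by a constant in $\cO$ so that its mean vanishes, and we apply the Bogovskii operator of $Y$. This gives a bounded operator $\cB_0:L^2(Y^l)\to H^1_0(Y)^3$ with $\dv\cB_0k=k$ in $Y^l$. By Piola's identity, $N^\xi:\nabla\varphi=\dv\big((N^\xi)^T\varphi\big)$. We can thus take $\cB k=\widehat\psi$ with $\psi(\xi)=\cE\big((N^\xi)^{-T}\cB_0k^\xi\big)$.
\end{proof}

For a function $w(t)\in\cH$ we set
$$E[w]^2=m(\dot w,\dot w)+\|\iota w\|^2+\|Dw\|^2,\qquad d[w]=\|D\dot w\|_l.$$

\begin{lemma}\label{leener}
Let $(w,q)$ solve (\ref{lin}). Assume that the solution and the data are causal and smooth in time, with $w$ valued in $\cH$ and the other functions valued in $L^2$. Then $E=E[w]$ and $d=d[w]$ satisfy
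\begin{equation}\label{ener}
E(t)^2+\int_0^td^2\le C\int_0^t\Big(E^2+\|g\|^2+\|H\|_l^2+\|\dot H\|_s^2+\|\dot k\|_l^2+\big(E+\|\dot k\|_l\big)\|\ddot k\|_l\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi=\cB(\dot N:Dw-\dot k)$. By (\ref{bog}),
$$\|\psi\|_{\cH}\le C\big(\|Dw\|_l+\|\dot k\|_l\big),\qquad \|\dot\psi\|_{\cH}\le C\big(E+d+\|\dot k\|_l+\|\ddot k\|_l\big).$$
The function $\phi=\dot w+\psi$ satisfies $N:D\phi=0$ in the liquid. Using it in (\ref{lin}) eliminates the pressure and gives
\begin{align*}
\dot J+\iint_l\bV D\dot w:D\dot w={}&m(\dot w,\dot\psi)+\iint(g-b\,\iota w)\cdot\iota\phi\\
&+\iint_l(H-\bB Dw):D\phi-\bV D\dot w:D\psi\\
&+\iint_s\Big(\frac12\dot{\bA}Dw-\dot H\Big):Dw+(H-\bA Dw):D\psi,
\end{align*}
where
$$J=\frac12m(\dot w,\dot w)+m(\dot w,\psi)+\iint_s\Big(\frac12\bA Dw-H\Big):Dw.$$
By (\ref{korn}) and Young's inequality,
$$\dot J+c\,d^2\le C\Big(E^2+\|g\|^2+\|H\|^2+\|\dot H\|_s^2+\|\dot k\|_l^2+E\|\ddot k\|_l\Big).$$
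By (\ref{gard}),
$$J\ge cE^2-C\big(\|Dw\|_l^2+\|\iota w\|^2+\|\dot k\|_l^2+\|H\|_s^2\big).$$
Since all the functions are causal, the four terms in the parenthesis are bounded respectively by $2\int_0^tEd$, $C\int_0^tE^2$, $2\int_0^t\|\dot k\|_l\|\ddot k\|_l$ and $T\int_0^t\|\dot H\|_s^2$. We integrate in time and apply Young's inequality to $Ed$.
\end{proof}

\begin{lemma}\label{leuni}
Problems (\ref{cell}) and (\ref{Phom}) have at most one regular solution. If $(\ep,f,U)\in\cU$, $1/\ep\in\mathbb N$ and $\Phi(\ep,f,U)=0$, then (\ref{restr}) is the only smooth solution of (\ref{Peps}).
\end{lemma}
\begin{proof}
Lemmas \ref{lecoer} and \ref{leener} hold with the same proofs in two other settings. For (\ref{cell}), take $\cH=H^1(\T)^3/\R^3$, $\iota=0$ and $D=\nabla_y$, and omit the integration in $\xi$. For (\ref{Peps}), take $\cH=H^1(\T)^3$, $\iota$ the identity and $D=\nabla$, and replace the integral in $\xi$ by the average over $\xi\in\ep\Z^3/\Z^3$.

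In each of the three cases, the difference $(w,q)$ of two solutions solves (\ref{lin}) with $\delta=0$, with the coefficients of the first solution and with Taylor remainders as data. Both solutions are piecewise smooth, and $\Sigma$ is affine in $(\dot F,p)$. With a constant depending on the two solutions, we therefore have
$$|g|\le C|\iota w|,\qquad |\dot H|\le C|Dw|\ \hbox{ in the solid},$$
$$|H|+|\dot k|\le C|Dw|,\quad |\ddot k|\le C\big(|Dw|+|D\dot w|\big)\ \hbox{ in the liquid}.$$
Then (\ref{ener}), Young's inequality and Gronwall's lemma give $w=0$. The test function $\cB q$ gives $q=0$.
\end{proof}

From now on, $\partial^\alpha$ denotes a derivative in $(t,x)$ only. We define
$$E_n=\sum_{|\alpha|\le n}E[\partial^\alpha w],\qquad d_n=\sum_{|\alpha|\le n}d[\partial^\alpha w],\qquad P_n=\sum_{|\alpha|\le n-1}\|\partial^\alpha q\|_l,$$
$$X_n=\sup_{t\le T}(E_n+P_n)+\|d_n\|_{L^2(0,T)}.$$

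\begin{lemma}\label{letan}
For causal piecewise smooth data, problem (\ref{lin}) with $\delta=0$ has a causal solution such that
\begin{equation}\label{tang}
X_n\le C_n(h_{n+2}+a_{n+2}h_2)\qquad\forall\,n\ge0.
\end{equation}
\end{lemma}
\begin{proof}
Take first $\delta>0$, so that $m$ is an equivalent scalar product on $\cH$. For causal functions, the constraint is equivalent to
$$N:D\ddot w=\ddot k-2\dot N:D\dot w-\ddot N:Dw.$$
The operator $N:D$ is onto by (\ref{bog}). Hence (\ref{lin}) is a well-posed saddle point problem for $(\ddot w,q)$, and it gives these unknowns as bounded affine functions of $(w,\dot w)$. This is a linear ordinary differential equation in $\cH$, which has a unique causal solution. If we translate the coefficients and the data in $x$, the equation depends smoothly on the translation. Thus all the derivatives $\partial^\alpha w$ and $\partial^\alpha q$ exist, with values in $\cH$ and $L^2$.

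Let us prove, uniformly in $\delta$, that
\begin{equation}\label{rec}
X_n\le C_n\Lambda_n,\qquad \Lambda_n:=h_{n+2}+\sum_{j=1}^na_{j+2}X_{n-j}.
\end{equation}
The pair $(\partial^\alpha w,\partial^\alpha q)$ solves (\ref{lin}) with data
$$g_\alpha=\partial^\alpha g-[\partial^\alpha,b]\iota w,\qquad k_\alpha=\partial^\alpha k-[\partial^\alpha,N]:Dw,$$
$$H_\alpha=\partial^\alpha H-\begin{cases}[\partial^\alpha,\bA]Dw&\hbox{in the solid},\\ {[\partial^\alpha,\bV]}D\dot w+[\partial^\alpha,\bB]Dw-[\partial^\alpha,N]q&\hbox{in the liquid}.\end{cases}$$
For $|\alpha|\le n-1$ we use the test function $\cB\partial^\alpha q$. The terms containing $\partial^\alpha\ddot w$ and $D\partial^\alpha\dot w$ are controlled by $E_n$, and the commutators by $\Lambda_n$. This gives, at every time,
\begin{equation}\label{pres}
P_n\le C_n(E_n+\Lambda_n).
\end{equation}

Now let $|\alpha|\le n$. In the commutators occurring in $\dot H_\alpha$ (solid), $H_\alpha$ (liquid), $\dot k_\alpha$ and $\ddot k_\alpha$, each term which contains $w$ is a derivative of order $i$ of $Dw$ times a derivative of order at most $n+2-i$ of a coefficient. There are three cases.
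\begin{itemize}
\item If $i<n$, its norm is at most $a_{n-i+2}X_i\le\Lambda_n$.
\item If $i=n$, its norm is at most $a_2E_n$.
\item The value $i=n+1$ occurs only in $\ddot k_\alpha$, when both time derivatives fall on $Dw$. The norm is then at most $a_1d_n$.
\end{itemize}
In the same way, $\|[\partial^\alpha,N]q\|_l\le C_n(P_n+\Lambda_n)$ and $\|g_\alpha\|\le C_n\Lambda_n$. Together with (\ref{pres}), this shows that
$$\|g_\alpha\|+\|H_\alpha\|_l+\|\dot H_\alpha\|_s+\|\dot k_\alpha\|_l\le C_n(E_n+\Lambda_n),\qquad \|\ddot k_\alpha\|_l\le C_n(d_n+E_n+\Lambda_n).$$
Adding the inequalities (\ref{ener}) for $|\alpha|\le n$, we obtain
$$E_n(t)^2+\int_0^td_n^2\le C_n\int_0^t\Big(E_n^2+\Lambda_n^2+(E_n+\Lambda_n)d_n\Big).$$
Young's inequality, Gronwall's lemma and (\ref{pres}) prove (\ref{rec}). Then (\ref{tang}) follows by induction, using (\ref{interp}) with $i=2$. A weak limit as $\delta\to0$ is the required solution.
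\end{proof}

It remains to estimate the derivatives in $y$. We fix a smooth bounded convex open set $Q\supset\overline Y$ whose closure does not meet $k+\overline\cO$ for $k\in\Z^3\setminus\{0\}$, and we put $Q^l=Q\setminus\overline\cO$. We denote by $\|\cdot\|_{(n)}$ the norm of $L^2(0,T;H^n(\cO)\times H^n(Q^l))$, keeping only the second factor for functions defined in $Q^l$.

\begin{lemma}\label{leloc}
Fix $\xi$, and define $S$ with the coefficients $\bA^\xi,\bB^\xi,\bV^\xi,N^\xi$ and with $\nabla$ in place of $D$. Let $z\in H^1(0,T;H^1_0(Q))^3$ and $\pi\in L^2((0,T)\times Q^l)$ satisfy $z(0)=0$ and
$$-\dv\big(S(z,\pi)-H\big)=r\ \hbox{ in }Q,\qquad N^\xi:\nabla z=k\ \hbox{ in }Q^l.$$
If $n\ge1$ and $\Theta_n:=\|H\|_{(n)}+\|r\|_{(n-1)}+\|\dot k\|_{(n)}$ is finite, then
$$\|\nabla z\|_{(n)}+\|\nabla\dot z_{|Q^l}\|_{(n)}+\|\pi\|_{(n)}\le C_n(\Theta_n+a_{n+2}\Theta_1).$$
\end{lemma}
\begin{proof}
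Fix a time and put $z^l=z_{|Q^l}$. The equations split into two classical problems.

In $\cO$, the function $z$ solves the Dirichlet problem for $-\dv(\bA^\xi\nabla\,\cdot\,)$ with boundary value $z^l$. By (\ref{reg}), this problem is strongly elliptic and uniquely solvable.

In $Q^l$, the pair $(\dot z,\pi)$ solves
$$\begin{cases}-\dv(\bV^\xi\nabla\dot z-\pi N^\xi)=r+\dv(\bB^\xi\nabla z^l-H),\\ N^\xi:\nabla\dot z=\dot k-\dot N^\xi:\nabla z^l,\end{cases}$$
with $\dot z=0$ on $\partial Q$, and with a traction on $\partial\cO$ determined by $z^l$, $z_{|\cO}$ and the data. After the change of variables $\Psi^\xi$ this is the Stokes system, with Dirichlet and traction conditions on disjoint components of the boundary. It is uniquely solvable, with no compatibility condition.

Both problems are elliptic in the sense of \cite{ADN}. Thus their solutions belong to $H^{n+1}$ and to $H^{n+1}\times H^n$ respectively, if the body force is in $H^{n-1}$, the divergence in $H^n$, the boundary value in $H^{n+1/2}$ and the traction in $H^{n-1/2}$. Let $s_n$ and $\theta_n$ be these norms of the solution and of the data, for either problem. We have $s_1\le C\theta_1$ uniformly, because the coefficients stay close to a compact family. We apply this estimate to the interior and tangential derivatives of order $n-1$, and recover the normal derivatives from the differentiated equations. Leibniz's rule gives
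$$s_n\le C_n\Big(\theta_n+\sum_{j=1}^{n-1}a_{j+1}s_{n-j}\Big),$$
and then $s_n\le C_n(\theta_n+a_n\theta_1)$ by induction and (\ref{interp}).

If $z^l\in H^{n+1}$, the first problem provides a traction in $H^{n-1/2}$, which is what the second one requires. Solving them successively, we obtain an equation $\dot z^l=\mathcal K(t)z^l+\ell(t)$, where $\ell$ depends only on the data. The operator $\mathcal K$ is bounded in $H^1$, and
$$\|\mathcal Kz^l\|_{H^{n+1}}\le C_n\big(\|z^l\|_{H^{n+1}}+a_{n+2}\|z^l\|_{H^2}\big),\qquad \|\ell\|_{(n+1)}\le C_n(\Theta_n+a_{n+2}\Theta_1).$$
This linear equation has a solution in $H^{n+1}$ with zero initial value, which equals $z^l$ by uniqueness in $H^1$. Gronwall's lemma, applied first for $n=1$ and then for general $n$, bounds $z^l$ and $\dot z^l$. The two elliptic estimates then bound $z_{|\cO}$ and $\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prtame}]
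Uniqueness follows from (\ref{ener}) and (\ref{bog}). Let $(w,q)$ be the solution given by Lemma \ref{letan}. For a function $h(t,x,y)$, let $[h]_n$ be the sum, over $j\le n$ and over the phases, of the $L^2$ norms in $(t,x,y)$ of $(\nabla_y+\ep\nabla_x)^jh$. Since $h^\xi(y+k)=h^{\xi+\ep k}(y)$ for $k\in\Z^3$, the quantity $[h]_n^2$ is equivalent to $\int_\T\|h^\xi\|_{(n)}^2d\xi$. We put
$$Z_n=[Dw]_n+[D\dot w_{|Y^l}]_n+[q]_n,$$
so that $Z_0\le CX_1$.

Equation (\ref{lin}) implies that, for a.e.\ $\xi$,
$$\dv(S-H)^\xi=\ep\,(\rho\,\iota\ddot w+b\,\iota w-g)^\xi\ \hbox{ in }\R^3.$$
We normalize $\varphi=w^{[\xi]}$ to have zero mean in $Q^l$, and we choose $\zeta\in C_c^\infty(Q)$ equal to one near $\overline Y$. Then $(\zeta\varphi,\zeta q^\xi)$ satisfies the equations of Lemma \ref{leloc}, with $H$, $r$, $k$ replaced by
$$\zeta H^\xi+\bV^\xi(\dot\varphi\otimes\nabla\zeta)+\bB^\xi(\varphi\otimes\nabla\zeta),$$
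$$-(S-H)^\xi\nabla\zeta-\ep\zeta(\rho\,\iota\ddot w+b\,\iota w-g)^\xi,\qquad \zeta k^\xi+N^\xi:(\varphi\otimes\nabla\zeta).$$
The terms containing $\nabla\zeta$ are supported in the liquid and are of lower order. Using Poincar\'e's inequality and (\ref{interp}), and integrating in $\xi$, we get for $n\ge1$
\begin{equation}\label{Zn}
Z_n\le C_n\Big(h_{n+1}+Z_{n-1}+[\iota\ddot w]_{n-1}+[\iota w]_{n-1}+a_{n+2}(h_2+X_1)\Big).
\end{equation}
By (\ref{iD2}),
\begin{equation}\label{Zn2}
[\iota\ddot w]_{n-1}+[\iota w]_{n-1}\le C_n\big(X_1+[D\ddot w]_{n-2}+[Dw]_{n-2}\big),
\end{equation}
where the last two terms are absent for $n=1$.

The same argument applies to $(\partial^\alpha w,\partial^\alpha q)$. Its data $g_\alpha$, $H_\alpha$, $\dot k_\alpha$ only involve derivatives $\partial^\beta$, $|\beta|<|\alpha|$, of $\iota w$, $Dw$, $D\dot w_{|Y^l}$ and $q$. An induction on $n$, and for each $n$ an induction on $|\alpha|$, shows that $Z_n$ is finite for all these pairs. Hence $\iota w$, $Dw$ and $q$ are piecewise smooth.

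We can now use the inequality for intermediate derivatives in $(0,T)\times\cO$ and $(0,T)\times Y^l$. For every $\theta>0$ it gives
$$[D\ddot w]_{n-2}\le\theta\,[Dw]_n+C_{n,\theta}X_n.$$
We insert this and (\ref{Zn2}) in (\ref{Zn}), and absorb the term in $\theta$. By (\ref{tang}) and induction,
$$X_n+Z_n\le C_n(h_{n+2}+a_{n+2}h_3).$$
In the variables $(t,\xi,y)$ each phase is a product domain, so the mixed derivatives are controlled in $L^2$ by the pure ones. The piecewise $H^n$ norms of $\iota w$, $Dw$ and $q$ therefore satisfy the same bound. Finally,
$$w_0=\langle\iota w\rangle,\qquad \nabla_yw_1=Dw-\nabla_x\iota w,\qquad\langle w_1\rangle=0.$$
Thus $(w,q)\in\cX$, and (\ref{tame}) follows from Sobolev's embedding and (\ref{anhn}).
\end{proof}

\section{The homogenization results}

We begin with the limit problem. Throughout this section $f$ is a smooth causal force on $\R\times\T$.

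\begin{theorem}\label{thlim}
There is a maximal time $T^*\in(0,\infty]$ such that (\ref{Phom}) has a regular solution on $[0,T]$ for every $T<T^*$. This solution is unique. Moreover, for every $T>0$ there exist $n\in\mathbb N$ and $\delta_1>0$ such that $T^*\ge T$ whenever $\|f\|_{C^n([0,T]\times\T)}<\delta_1$.
\end{theorem}

We denote this solution by $\eta$ and its cell solutions by $\chi$ and $p$, and we put $F=\nabla_x\eta+\nabla_y\chi$. Our main result is the following.

\begin{theorem}\label{thhom}
Let $T<T^*$. There exists $\ep_0>0$ such that, for $\ep\le\ep_0$ with $1/\ep\in\mathbb N$, problem (\ref{Peps}) has a unique smooth solution on $[0,T]$. It has the following properties.
\begin{enumerate}
\item[(i)] The maps $\eta_\ep(t,\cdot)$ and their inverses are Lipschitz, uniformly in $t$ and $\ep$. In particular, the distance between two particles is at least $c\ep$.
\item[(ii)] For every $j\ge0$,
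\begin{equation}\label{rate}
\begin{aligned}
\big\|\partial_t^j(\eta_\ep-\eta)\big\|_{L^\infty}&+\big\|\partial_t^j\big(\nabla\eta_\ep-F(t,x,x/\ep)\big)\big\|_{L^\infty}\\
&+\big\|\partial_t^j\big(p_\ep-p(t,x,x/\ep)\big)\big\|_{L^\infty}\le C_j\ep.
\end{aligned}
\end{equation}
\item[(iii)] There are continuous, piecewise smooth functions $\eta^{(j)}(t,x,y)$, $j\ge1$, with $\eta^{(1)}-\chi$ independent of $y$, such that for every $n\ge1$
$$\Big\|\eta_\ep-\eta-\sum_{j=1}^n\ep^j\eta^{(j)}(t,x,x/\ep)\Big\|_{W^{1,\infty}((0,T)\times\T)}\le C_n\ep^n.$$
\end{enumerate}
\end{theorem}

We use the Nash--Moser theorem in the following form (\cite{Ham}, Theorems II.3.1.1 and III.1.1.1). Recall that a continuous map $P$ between graded Fr\'echet spaces is \emph{tame} if locally $|P(z)|_n\le C_n(1+|z|_{n+n_0})$ for some $n_0$ and all $n$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame.

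\medskip
\emph{Let $P$ be a smooth tame map from an open subset of a tame Fr\'echet space into a tame Fr\'echet space. Assume that $P'(z)$ is bijective for every $z$, and that $(z,K)\mapsto P'(z)^{-1}K$ is continuous and tame. Then $P$ is locally invertible, and its local inverses are smooth tame.}
\medskip

\begin{proof}[Proof of Theorems \ref{thlim} and \ref{thhom}]
\emph{Step 1: the implicit function.} The space of smooth functions on $[0,T+1]\times\T\times\T$ which vanish to infinite order on the boundary is tame (\cite{Ham}, Section II.1.3). Seeley's extension operator \cite{See}, applied across $t=T$ and across $\partial\cO$, shows that the causal smooth functions on each phase form a tame direct summand of it. The conditions of continuity and zero mean on $u_1$ define the ranges of tame projections. Hence $\cX$ is tame, and so is the space of forces.

The map $\Phi$ is built from nonlinear differential operators, composition with $f$, the mean in $y$ and the solution operator in (\ref{Phi}). It is therefore smooth tame (\cite{Ham}, Section II.2).

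Let $\bar U$ be a regular solution on $[0,T]$ for a force $\bar f$, and consider on $\cU$ the map
$$P(\ep,f,U)=\big(\ep,f,\Phi(\ep,f,U)\big).$$
Its derivative is triangular. By Proposition \ref{prtame}, $L_z=\partial_U\Phi(z)$ is invertible for every $z\in\cU$, and the inverse satisfies (\ref{tame}). The identity
$$L_z^{-1}-L_{z'}^{-1}=L_z^{-1}(L_{z'}-L_z)L_{z'}^{-1}$$
and (\ref{tame}) show that the inverse is also continuous. The Nash--Moser theorem gives a smooth map $(\ep,f)\mapsto U(\ep,f)\in\cX$, defined near $(0,\bar f)$, such that
\begin{equation}\label{family}
\Phi\big(\ep,f,U(\ep,f)\big)=0,\qquad U(0,\bar f)=\bar U,\qquad \big(\ep,f,U(\ep,f)\big)\in\cU.
\end{equation}

\emph{Step 2: the limit problem.} Take $\bar f=0$ and $\bar U=0$. Then $U(0,f)$ is a regular solution on $[0,T]$ for every $f$ in a neighborhood of zero. For a general force, choose a smooth function $\vartheta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $f$ vanishes to infinite order at $t=0$, the forces $\vartheta(t/\tau)f$ tend to zero in $C^\infty$ as $\tau\to0$. For $\tau$ small we thus obtain a regular solution for $f$ on $[0,\tau]$. Together with Lemma \ref{leuni}, this proves Theorem \ref{thlim}.

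\emph{Step 3: the microscopic problem.} Take $\bar f=f$ and $\bar U=(\eta-x,\chi,p)$. By (\ref{family}), formula (\ref{restr}) with $U=U(\ep,f)$ defines a smooth solution of (\ref{Peps}) on $[0,T]$. It is unique by Lemma \ref{leuni}. Since $\ep\mapsto U(\ep,f)$ is smooth with values in $\cX$, we have $|U(\ep,f)-\bar U|_n\le C_n\ep$ for every $n$. This gives (ii), and then (i) follows from Lemma \ref{leinj}.

For (iii), we expand $\iota u=u_0+\ep u_1$ to order $n$ at $\ep=0$. The remainder is $O(\ep^{n+1})$ in the norm $|\cdot|_1$, and the substitution $y=x/\ep$ costs one power of $\ep$ in the gradient.
\end{proof}

We now return to Eulerian variables. The density, the velocity and the Cauchy stress of the mixture are given by
$$\varrho_\ep\circ\eta_\ep=\frac{\rho(x/\ep)}{\det\nabla\eta_\ep},\qquad v_\ep\circ\eta_\ep=\dot\eta_\ep,\qquad \sigma_\ep\circ\eta_\ep=\frac{\Sigma_\ep\nabla\eta_\ep^T}{\det\nabla\eta_\ep},$$
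where $\Sigma_\ep$ is the stress in (\ref{Peps}). An admissible history satisfies $\det G=\langle\det F\rangle>0$. Hence $\eta(t,\cdot)$ is a diffeomorphism, and we can define
$$\mathcal T[G]=\frac{\cP[G]\,G^T}{\det G},\qquad \varrho\circ\eta=\frac{\langle\rho\rangle}{\det\nabla\eta},\qquad v\circ\eta=\dot\eta,\qquad \sigma\circ\eta=\mathcal T[\nabla\eta].$$

\begin{theorem}\label{thlaw}
Let $T<T^*$. Then $\|v_\ep-v\|_{L^\infty}\le C\ep$, and $\varrho_\ep$, $\sigma_\ep$ converge weakly-$*$ in $L^\infty((0,T)\times\T)$ to $\varrho$, $\sigma$. The limits satisfy
\begin{equation}\label{euler}
\partial_t\varrho+\dv(\varrho v)=0,\qquad \varrho\,(\partial_tv+v\cdot\nabla v)=\dv\sigma+\varrho f.
\end{equation}
For every admissible history $G$, the matrix $\mathcal T[G](t)$ is symmetric and depends only on the restriction of $G$ to $[0,t]$. If $R$ is a history of rotations, then $RG$ is admissible and
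\begin{equation}\label{frame}
\mathcal T[RG]=R\,\mathcal T[G]\,R^T.
\end{equation}
Finally,
\begin{equation}\label{dissip}
\cP[G]:\dot G=\frac d{dt}\int_\cO W(F)\,dy+2\mu\int_{Y^l}|\sym(\dot FF^{-1})|^2dy.
\end{equation}
\end{theorem}
\begin{proof}
By (\ref{rate}), $|v_\ep-v|\circ\eta_\ep\le|\dot\eta_\ep-\dot\eta|+C|\eta_\ep-\eta|\le C\ep$. For a continuous function $\varphi$, a change of variables and (\ref{rate}) give, at every time,
$$\int_\T\sigma_\ep\varphi\,dx=\int_\T\Sigma_\ep\nabla\eta_\ep^T\,\varphi(\eta_\ep)\,dx\to\int_\T\langle\Sigma F^T\rangle\,\varphi(\eta)\,dx.$$
Since $\dv_y\Sigma=0$, we have $\langle\Sigma F^T\rangle=\cP[G]G^T$. This identifies the limit of $\sigma_\ep$. It also proves that $\mathcal T[G]$ is symmetric, because $\Sigma F^T$ is symmetric by (\ref{hypW}) and (\ref{stress}). The density is treated in the same way, and (\ref{euler}) is the Eulerian form of (\ref{Phom}).

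The dependence on the past only follows from Lemma \ref{leuni}. If $(\chi,p)$ is a regular solution of (\ref{cell}) for $G$, then $(R\chi,p)$ is a regular solution for $RG$, with stress $R\Sigma$. This gives (\ref{frame}). The test function $\dot\chi$ in (\ref{cell}) gives $\cP[G]:\dot G=\langle\Sigma:\dot F\rangle$. This is (\ref{dissip}), since $\cof F:\dot F=0$ in $Y^l$.
\end{proof}

\begin{remark}[The memory is always present]
At rest, the linearization of (\ref{cell}) is a cell problem of the kind studied in \cite{San}. For a Laplace variable $s>0$, its transfer function is the quadratic form on symmetric matrices $\Xi$ given by
$$a_\Xi(s)=\min\Big\{\int_\cO W''(I)e(\phi):e(\phi)\,dy+2\mu s\int_{Y^l}|e(\phi)|^2dy\Big\}.$$
The minimum is taken over the fields with $\phi-\Xi y$ periodic and $\dv\phi=0$ in $Y^l$. For a linear law depending only on the present strain and strain rate, $a_\Xi$ would be affine in $s$. Let us check that this is false for every trace-free $\Xi\ne0$.

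There is a competitor which vanishes in $\cO$, so $0\le a_\Xi(s)\le Cs$. If $a_\Xi$ is affine, it is therefore linear, and the minimizer $\phi$ for $s=1$ is a minimizer for every $s$. Letting $s\to0$, we see that $\phi$ is rigid in each particle. Letting $s\to\infty$, we see that it solves the Stokes system in the liquid with zero traction. Subtract the rigid motion of one particle and extend the pressure by zero inside it. We obtain a Stokes flow which vanishes on an open set. By analyticity $\phi$ is rigid in the liquid, and so $\Xi=0$.
\end{remark}

Our last result shows that the hypothesis of regularity allows large rearrangements of the particles. Its proof follows Tikhonov's classical argument for fast relaxation.

\begin{proposition}\label{prlarge}
Let $\cO$ be the ball of center $0$ and radius $r<1/2$, and let $W$ be isotropic. Let $\eta$ be any smooth motion of $\T$ on $[0,T]$, equal to the identity for $t\le0$, such that
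\begin{equation}\label{lattice}
\det\nabla\eta=1,\qquad |\nabla\eta(t,x)k|>2r\quad\forall\,k\in\Z^3\setminus\{0\}.
\end{equation}
If $W$ is replaced by $W/\kappa$ with $\kappa>0$ small enough, then $\eta$ is a regular solution of (\ref{Phom}) on $[0,T]$ for a suitable force.
\end{proposition}
\begin{proof}
It is enough to solve (\ref{cell}) for $G=\nabla\eta(\cdot,x)$, smoothly in $x$. Then (\ref{Phom}) defines $f$.

\emph{Step 1: an equation for the interface.} The unknown is the position $\gamma\in H^{9/2}(\partial\cO)^3$ of the interface, normalized to have zero mean. We write $|\cdot|$ for the norm of this space. For $\gamma$ near a rotation, the implicit function theorem gives an equilibrium of the ball in $H^5(\cO)^3$ with boundary value $\gamma$. Its traction $\tau(\gamma)\in H^{7/2}(\partial\cO)^3$, computed with $W$, is a smooth function of $\gamma$, and
$$\tau\big(R(y+z)\big)=R\,\cL z+O(|z|^2),\qquad R\in SO(3),$$
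where $\cL$ is the Dirichlet-to-Neumann map of linear elasticity.

By (\ref{lattice}), the translates of the particle by $G\Z^3$ have disjoint closures. Outside them we solve the Stokes system with traction $\tau(\gamma)/\kappa$, asking the velocity to be the sum of a periodic field and the linear field $\dot GG^{-1}$. After pulling back to a fixed domain, the solution depends smoothly on $(\gamma,G)$ in $H^5\times H^4$. Its trace gives the smooth ordinary differential equation
\begin{equation}\label{ode}
\dot\gamma=-\kappa^{-1}\cM(\gamma,G)\tau(\gamma)+\mathcal V(\gamma,G)\dot G.
\end{equation}
Here $\cM$ is the Neumann-to-Dirichlet map of the periodic Stokes problem. It is symmetric and nonnegative, and its kernel consists of the uniform pressures. The enclosed volume is conserved, because $\det G=1$.

Near the rotations, the embeddings which enclose the volume $|\cO|$ can be written
$$\gamma=R\big((1+\beta(z))y+z\big),\qquad R\in SO(3),\quad z\in\mathcal Z,$$
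where $\beta$ is smooth, $\beta(z)=O(|z|^2)$, and $\mathcal Z$ is the space of fields which are $L^2$-orthogonal to $y$ and to the infinitesimal rigid motions. In these coordinates (\ref{ode}) becomes
\begin{equation}\label{ode2}
\dot z=-\kappa^{-1}\big(\mathcal Az+O(|z|^2)\big)+O(1),\qquad |\dot R|\le C\big(1+\kappa^{-1}|z|\big).
\end{equation}
Here $\mathcal A=\Pi\,\cM(y,R^TG)\,\cL$ is a bounded operator on $\mathcal Z$, and $\Pi$ is the projection which removes the rigid part.

\emph{Step 2: $s+\mathcal A$ is invertible for $\operatorname{Re}s\ge0$.} If $sz+\mathcal Az=0$, then, in the $L^2$ scalar product,
$$s(z,\cL z)+(\cM\cL z,\cL z)=0.$$
For $s\ne0$ this gives $(z,\cL z)=0$. For $s=0$ it shows that $\cL z$ is a uniform pressure, and again $(z,\cL z)=0$, since $z$ has zero flux. Hence $z=0$.

Let now $h\in\mathcal Z$. For $s\ne0$, consider the periodic transmission problem between linear elasticity in $\cO$ and the Stokes system with viscosity $s\mu$ outside, with continuous traction and with the jump $h/s$ between the inner and outer traces. Its form is coercive modulo constants after multiplication by $e^{-i\arg(s)/2}$. It has a solution, which is piecewise $H^5$ by elliptic regularity. Applying $\Pi$ to the inner trace, we get $z\in\mathcal Z$ with $sz+\mathcal Az=h$.

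For $s=0$, we solve the Stokes problem with boundary velocity $-h$ plus the infinitesimal rotation which cancels the torque. The total force vanishes by periodicity. We then solve the elastic Neumann problem with the resulting traction, and we choose the free constant in the pressure so that the solution has zero flux. This gives $z\in\mathcal Z$ with $\mathcal Az=h$.

\emph{Step 3: existence up to time $T$.} By Step 2, $e^{-\theta\mathcal A}$ decays exponentially as $\theta\to\infty$. The quadratic form
$$V(z)=\int_0^\infty|e^{-\theta\mathcal A}z|^2d\theta$$
is thus equivalent to $|z|^2$. It depends smoothly on $(R,G)$, which stays in a compact set. From (\ref{ode2}),
$$\dot V\le-\kappa^{-1}|z|^2\big(1-C|z|\big)+C|z|.$$
As $z(0)=0$, we obtain $|z|\le C\kappa$ for $\kappa$ small. So the solution of (\ref{ode}) exists on $[0,T]$, and it is smooth in $(t,x)$.

\emph{Step 4: regularity.} By isotropy, for every $R_0\in SO(3)$ the function $y\mapsto\gamma(t,x,R_0y)$ solves (\ref{ode}) with initial value $R_0y$. It depends smoothly on $R_0$, and therefore $\gamma$ is $C^\infty$ in $(t,x,y)$. By elliptic regularity, so are the deformation of the particle and the velocity and pressure of the liquid. The flow of this velocity defines the deformation in $Y^l$. After subtracting a mean value, we get a piecewise smooth solution of (\ref{cell}). It satisfies (\ref{reg}), because in $\cO$ the matrix $F$ is within $C\kappa$ of a constant rotation.
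\end{proof}

\begin{remark}[Large shear]
The motion $\eta=x+\lambda(t)\sin(2\pi x_2)e_1$ satisfies (\ref{lattice}) for every smooth causal $\lambda$ and every $r<1/2$, that is, for every volume fraction below $\pi/6$. In Theorem \ref{thhom}, adjacent layers of particles can thus slide past each other by any prescribed number of periods, provided that the particles are stiff enough. The required stiffness does not depend on $\ep$. By (\ref{family}), the conclusion persists for all nearby forces.
\end{remark}

\begin{remark}[Limits of the method]
We have assumed that there are no walls and that the mixture starts from rest, which excludes boundary layers and initial layers. Periodicity is used to pass from Sobolev bounds in $(x,y)$ to pointwise bounds on the strain, and we have no substitute for this step for a random arrangement. Nothing is claimed after $T^*$, when the limit solution may lose smoothness or the particles of a cell may touch or buckle.
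\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} 17 (1964), 35--92.

\bibitem{BFRZ} M. Bravin, E. Feireisl, A. Roy, A. Zarnescu. On the impact of clusters of rigid balls on the motion of a viscous fluid. arXiv:2607.16470.

\bibitem{CaHo} J. Casado-D\'{\i}az, A. R. Hormigo-Molina. Memory effects in the homogenization of a viscous fluid containing small elastic particles. arXiv:2610.23819.

\bibitem{Cla} F. H. Clarke. On the inverse function theorem. \emph{Pacific J. Math.} 64 (1976), 97--102.

\bibitem{CoSh} D. Coutand, S. Shkoller. The interaction between quasilinear elastodynamics and the Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 179 (2006), 303--352.

\bibitem{Due} M. Duerinckx. Semi-dilute rheology of particle suspensions: derivation of Doi-type models. arXiv preprint, 2023.

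\bibitem{DuGl} M. Duerinckx, A. Gloria. Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions. \emph{Arch. Ration. Mech. Anal.} 239 (2021), 1025--1060.

\bibitem{Fle} F. Fleury. Propagation of waves in a suspension of solid particles. \emph{Wave Motion} 2 (1980), 39--50.

\bibitem{Gah} M. Gahn. Extension operators and Korn inequality for variable coefficients in perforated domains with applications to homogenization of viscoelastic non-simple materials. \emph{Calc. Var. Partial Differential Equations} 63 (2024).

\bibitem{GiMi} R. P. Gilbert, A. Mikeli\'c. Homogenizing the acoustic properties of the seabed: Part I. \emph{Nonlinear Anal.} 40 (2000), 185--212.

\bibitem{GoMi} J. D. Goddard, C. Miller. Nonlinear effects in the rheology of dilute suspensions. \emph{J. Fluid Mech.} 28 (1967), 657--673.

\bibitem{Ham} R. S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

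\bibitem{HLM} R. M. H\"ofer, M. Leocata, A. Mecherbet. Derivation of the viscoelastic stress in Stokes flows induced by non-spherical Brownian rigid particles through homogenization. arXiv:2202.09317.

\bibitem{HMS} R. M. H\"ofer, A. Mecherbet, R. Schubert. Derivation of the monokinetic Vlasov--Stokes equations. arXiv:2511.14612.

\bibitem{HoSc} R. M. H\"ofer, R. Schubert. The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021), 1897--1927.

\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch. Coherent and focusing multidimensional nonlinear geometric optics. \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995), 51--113.

\bibitem{LeSa} T. L\'evy, E. Sanchez-Palencia. Suspension of solid particles in a Newtonian fluid. \emph{J. Non-Newtonian Fluid Mech.} 13 (1983), 63--78.

\bibitem{Mul} S. M\"uller. Homogenization of nonconvex integral functionals and cellular elastic materials. \emph{Arch. Rational Mech. Anal.} 99 (1987), 189--212.

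\bibitem{NeSc} S. Neukamm, M. Sch\"affner. Quantitative homogenization in nonlinear elasticity for small loads. \emph{Arch. Ration. Mech. Anal.} 230 (2018), 343--396.

\bibitem{Nol} W. Noll. A mathematical theory of the mechanical behavior of continuous media. \emph{Arch. Rational Mech. Anal.} 2 (1958), 197--226.

\bibitem{Ros} R. Roscoe. On the rheology of a suspension of viscoelastic spheres in a viscous liquid. \emph{J. Fluid Mech.} 28 (1967), 273--293.

\bibitem{San} E. Sanchez-Palencia. \emph{Non-Homogeneous Media and Vibration Theory.} Lecture Notes in Physics 127, Springer, 1980.

\bibitem{See} R. T. Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.

\end{thebibliography}

\end{document}
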